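# The Percolation Threshold of 2D Random Field Ising Magnets at Weak Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the percolation threshold $H_c$ of the square-lattice random field Ising ground state vanishes with the strength $\Delta$ of the Gaussian disorder. We prove that $H_c\ge\exp(-C\Delta^{-10/3})$ and that this bound is sharp up to the constant $C$. In zero external field the domains stop spanning at a length $L_p$ with $\log L_p\asymp\Delta^{-10/3}$, which exceeds every power of the break-up length. Both forms of the threshold line proposed by Seppälä and Alava therefore fail at weak disorder.

## I. INTRODUCTION

Imry and Ma [1] predicted that arbitrarily weak random fields destroy ferromagnetic order in two dimensions. Aizenman and Wehr [2] proved this, and the influence of the boundary is now known to decay exponentially at every disorder strength [3,4]. These theorems do not say how far the domains of equal spins extend.

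Seppälä and Alava [5] studied that question with exact ground state computations. They found a threshold field $H_c(\Delta)$ for the percolation of up spins and fitted it by $(\Delta-\Delta_c)^{2.05}$, with $\Delta_c\approx1.65$. They noted that their data also allow $H_c\sim\Delta^2e^{-13/\Delta^2}$, in which case spanning ends at about the sixth power of the break-up length $L_b$. Környei and Iglói [6] supported a zero-field transition, while Stevenson and Weigel [7] found none down to $\Delta=1.45$. We know of no published rigorous estimate of $H_c$ at weak disorder.

The Hamiltonian is
$$\mathcal H=-\sum_{\langle xy\rangle}S_xS_y-\sum_x(h_x+H)S_x,\qquad h_x=\Delta g_x,\tag{1}$$
with independent standard Gaussians $g_x$, $x\in\mathbb Z^2$. The infinite-volume ground state is almost surely unique [2]. Let $H_c$ be the infimum of the fields at which it has an infinite nearest-neighbor cluster of up spins.

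Write $\Lambda_n(x)=x+[-n,n]^2$ and $\Lambda_n=\Lambda_n(0)$. Let $\Pi(n)$ be the probability, at $H=0$, that an up path joins $\Lambda_n$ to $\partial\Lambda_{2n}$. The *spanning length* $L_p$ is the least $n$ with $\Pi(n)<\eta_0$, where $\eta_0$ is a sufficiently small absolute constant.

**Theorem.** *There are constants $c,C>0$ such that, for all sufficiently small $\Delta$,*
$$\exp(-C\Delta^{-10/3})\le H_c(\Delta)\le\exp(-c\Delta^{-10/3}),\tag{2}$$
$$\exp(c\Delta^{-10/3})\le L_p(\Delta)\le\exp(C\Delta^{-10/3}),\tag{3}$$
*and at $H=0$ the domain of the origin reaches distance $n$ with probability at most $Ce^{-cn/L_p}$. Moreover, $H_c(\Delta)>0$ for every $\Delta>0$.*

The principal results are the lower bound on $H_c$ and the upper bound on $L_p$. The opposite bounds show that they cannot be improved.

The break-up length, argued by Binder [8] to be $\exp(A/\Delta^2)$, was shown by Ding and Wirth [9] to satisfy $\log L_b\asymp\Delta^{-4/3}$. Their proof is related to the Leighton–Shor matching theorem [10]; see [11] for continuum interfaces. Our theorem thus gives $\log L_p\asymp(\log L_b)^{5/2}$.

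Heuristically, $10/3=2+4/3$. Both spin orientations can be blocked only where two domain walls touch at a plaquette. Long walls prefer to cut this corner. Preventing that costs a factor $e^{-\Theta(\Delta^{-2})}$ on each of $\Theta(\Delta^{-4/3})$ dyadic scales. To bound $H_c$ from below, we show that such contacts can be produced at no greater cost, even when they must decide a distant crossing event. This is a quantitative form of the enhancement method of Aizenman and Grimmett [12].

Section II collects the tools. Section III bounds the length governing exponential decay. The published bound is doubly exponential [13], so we prove the estimate that we need. Section IV deduces (2) from (3), and Section V proves (3). Section VI concludes.

## II. METHOD

Paths are nearest-neighbor paths, and $*$-paths may also take diagonal steps. Constants $c,C$ do not depend on $\Delta$ or on any length. Integer parts are omitted.

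We identify a configuration with its set $A$ of up spins. Up to a factor 2 and a constant, its energy is
$$\mathcal E(A)=\operatorname{Per}(A)-h(A)-H|A|,$$
where $\operatorname{Per}$ counts boundary bonds and $h(A)=\sum_{x\in A}h_x$. This function is submodular, so ground states increase with the fields and with the boundary condition.

Let $A_U^\pm$ be the ground states in a finite set $U$ with all outside spins up or down. They enclose the infinite-volume state $A_\infty$. The *disagreement set* $D_U=A_U^+\setminus A_U^-$ shrinks on $U$ when the domain is enlarged, and each of its components reaches the boundary of $U$. Put $m(n)=P(0\in D_{\Lambda_n})$ at $H=0$.

We also use the *envelopes*
$$\underline A_r=\bigcup_xA^-_{\Lambda_r(x)},\qquad \overline A_r=\bigcap_xA^+_{\Lambda_r(x)},\qquad G_r=\overline A_r\setminus\underline A_r .$$
Their values at a site depend on the fields within distance $2r$. A ground state in $U$ whose boundary condition lies between the envelopes stays between them. To see this, compare it with $A^\pm_{\Lambda_r(x)}$ in $U\cap\Lambda_r(x)$.

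The following comparison is of the type used in [3].

**Lemma 1.** *Let $A,A'$ be ground states in $U$ for the fields $h$ and $h+\phi$, with any boundary conditions, and let $V=A\setminus A'$. For $B\subset V\cap U$, the sum $\phi(B)$ is at most twice the number of bonds between $B$ and $V\setminus B$.*

*Proof.* Neither removing $B$ from $A$ nor adding it to $A'$ lowers the energy. Add these two inequalities. The terms $h(B)$ cancel. A bond leaving $B$ contributes $2$ if it ends in $V$, and at most $0$ otherwise. ∎

Besides the Harris inequality and Gaussian concentration, we use the following facts.

**(a) Shifts.** Adding $\phi$ to the fields changes any probability by at most $\|\phi\|_2/\Delta$. Also $P_0(E)\ge P_\phi(E)^2e^{-\|\phi\|_2^2/\Delta^2}$, by Cauchy–Schwarz.

**(b) Peierls counting.** Suppose that the blocks of a grid are bad with small probability at most $\rho$, with a bounded range of dependence. Except with probability $e^{-2i}$, every $*$-connected set of $i$ blocks containing a given block has at most $Ci/\log(1/\rho)$ bad blocks.

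**(c) Lattice animals** [9, Sec. 2.4]. For $N\ge2$,
$$E\max_{\emptyset\ne Y\subset\Lambda_N}\frac{|g(Y)|}{\operatorname{Per}(Y)}\le C(\log N)^{3/4}.$$
This is stated there for connected sets. The general case follows by summing over components.

**(d) Crossings** [14]. Consider a positively associated bond percolation that is invariant under the symmetries of $\mathbb Z^2$. The probability of crossing a rectangle the long way is at least $\psi$ of the probability of crossing it the short way, where $\psi$ is an increasing homeomorphism of $[0,1]$ depending only on the aspect ratio. We apply this to bonds with two up ends. By Harris's inequality it also yields circuits in annuli.

**(e) Influences.** Let $f$ be an increasing $\{0,1\}$-valued function of finitely many $g_x$. Put $\mu(B)=E[f\,g(B)]$. Suppose that an algorithm determining $f$ inspects $g_x$ with probability $\delta_x$. Then
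$$\operatorname{Var}f\le C\sum_x\delta_x\mu(x),\qquad \mu(B)\le\Big(\sum_{x\in B}\delta_x\Big)^{1/2}.\tag{4}$$
The first bound is the OSSS inequality [15]: $f$ is a threshold function of each $g_x$, so resampling $g_x$ changes it with probability at most $C\mu(x)$. The second is that of O'Donnell and Servedio [16]: only inspected variables contribute to $\mu(B)$, and their sum is a martingale.

## III. DESTRUCTION OF FERROMAGNETIC ORDER

**Proposition 1.** *For small $\Delta$, $m(n)\le Ce^{-cn/\xi}$ with $\xi=\exp(C\Delta^{-4/3})$.*

Here $H=0$, $\lambda=\log(1/\Delta)$ and $M=\Delta^{-5}$. All lengths in the proof are below $\exp(\Delta^{-2})$. A probability is *overwhelming* if it is at least $1-e^{-cM}$. This property survives union bounds over all positions.

### A. Mass, cuts and holes

Fix a small constant $\eta$. For dyadic $n$ we define three quantities.

- The *mass* $t(n)n^2$ is the least integer exceeded by $X_n=|D_{\Lambda_{2n}}\cap\Lambda_n|$ with probability at most $\eta$.
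- The *cut cost* $\tau(n)n$ is the least integer such that, with probability at least $1-2\eta$, some $*$-circuit around $\Lambda_{n/2}$ in $\Lambda_n$ has at most that many sites in $D_{\Lambda_{2n}}$.
- A *hole* of scale $n$ is a path from $\partial\Lambda_n$ to $\partial\Lambda_{2n}$ that is up in $A^-_{\Lambda_{4n}}$ or down in $A^+_{\Lambda_{4n}}$. Its probability is $p(n)$. Put $\Sigma(n,n')=\sum_{n\le k<n'}p(k)$, summed over dyadic $k$.

If $t(n)=0$, then (b) gives exponential decay of $m$ on the scale $n$. We therefore assume $t\ge n^{-2}$ on the scales considered, and seek a contradiction. Put $\kappa=\tau/t$. Averaging over square circuits gives $\kappa\le C$.

In the absence of a hole, each up component of $A^-_{\Lambda_{4n}}$ meeting $\Lambda_n$ lies in $\Lambda_{2n}$, and hence in $A^-_{\Lambda_{2n}}$. The same holds with signs reversed. Iterating gives
$$D_{\Lambda_{2n'}}\cap\Lambda_n=D_{\Lambda_{2n}}\cap\Lambda_n\quad\text{except with probability }\Sigma(n,n').\tag{5}$$

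A *cut* along a segment $I$, at resolution $v$, is a $*$-connected set that stays within $v$ of $I$ and comes within $v$ of both its ends. Its cost in $G_w$ is the number of its sites in $G_w$.

We say that $\mathsf C(\tau,w)$ holds if, for all $N\ge v\ge w$, the following event has probability at least $1-(N/w)^2e^{-v/w}$: every segment $I\subset\Lambda_N$ has a cut at resolution $v$ of cost at most $\tau(|I|+v)$ in $G_w$. For $k\ge100v$, four cuts then provide a circuit of cost $C\tau k$ in an annulus of radii $k/2$ and $k$. We use such circuits to join cuts that end near one another.

We always have
$$\mathsf C(C\tau(n),Cn).\tag{6}$$
Indeed, call $z\in n\mathbb Z^2$ good if the circuit defining $\tau(n)$ exists around $z$. Circuits of neighboring good blocks cross. Cover $I$ by a chain of at least $j=v/Cn$ blocks and add the adjacent bad clusters. By (b), these clusters have fewer than $j$ blocks each and at most double the size of the chain. The circuits of the exterior boundary blocks form the required cut.

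**Lemma 2.** *There is a constant $p_*>0$ with the following property. Let $n'$ be the first scale with $\Sigma(n,n')\ge\eta/10$. If $p\le p_*$ on $[n,2n']$, then $\kappa(n')\le\kappa(n)/2$.*

*Proof.* We show that the mass falls by at most a fixed factor, while the cut cost falls by an arbitrarily large one.

*Mass.* Pack $\Lambda_{n'}$ with disjoint boxes of radius $n$. Their number is large when $p_*$ is small. By Chebyshev's inequality, with probability at least $0.9$ a fraction at least $\eta/2$ have $X_n\ge t(n)n^2$. By (5) and Markov's inequality, with probability at least $1/2$ a fraction at most $\eta/4$ lose any disagreement site when the boundary is moved to $\partial\Lambda_{2n'}$. Hence $t(n')\ge c\,t(n)$, with $c$ independent of $p_*$.

*One scale of holes.* Let $0<p=p(k)\le p_*$ and $k\ge p^{-3}w$. We claim that
$$\mathsf C(\tau,w)\ \Longrightarrow\ \mathsf C\big((1-cp^{2/3})\tau,\;p^{-7}k\big).\tag{7}$$
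Put $u=p^{-2/3}$ and divide a segment into pieces of length $uk$. Around the middle third of each piece take the rectangle of half-width $\sqrt u\,k/4$. It contains $c/p$ disjoint boxes of radius $4k$. By rotation symmetry, each box has probability at least $p/2$ of containing a hole whose ends differ by at least $k/\sqrt2$ along the segment.

Thus the rectangles contain such holes independently, each with probability at least $c$. A hole costs nothing in $G_{4k}$. Going straight to one of its ends, and straight on from the other, uses a length at most
$$uk-k/\sqrt2+3k/16\le uk-k/2 .$$
Use cuts at resolution $pk$ for the straight parts. The joints cost $C\tau pk$ per piece.

Let $N=p^{-6}k$. Apply Chernoff's bound, with a union bound over endpoints in $k\mathbb Z^2$. Except with probability $e^{-1/p}$, every $I\subset\Lambda_{3N}$ has a cut at resolution $pN$ of cost at most
$$(1-cp^{2/3})\tau|I|+C\tau pN .$$
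Call a block of size $N$ good if this holds around it. Along longer segments, (b) bounds the fraction of bad blocks by $Cp$. Bypass their clusters as in (6), at cost $C\tau N$ per bad block. Since $p\ll p^{2/3}$, this proves (7).

*Many scales.* Give each scale $k$ the interval $[p(k)^3k,\,p(k)^{-7}k]$. Discard those whose intervals are not contained in $[Cn,n'/C]$. Their total probability is at most $Cp_*\log(1/p_*)$.

From the rest, select disjoint intervals greedily in decreasing order of $p$. A selected scale of probability $p$ excludes a scale $d$ dyadic steps away only if the latter has probability at most $\min(p,e^{-cd})$. It therefore excludes a total of at most $Cp\log(1/p)$. Consequently the selected scales satisfy
$$\sum p^{2/3}\ge c\eta\,p_*^{-1/3}/\log(1/p_*).$$
By (6) and (7), the ratio $\tau(n')/\tau(n)$ is as small as we wish when $p_*$ is small. ∎

### B. The Imry–Ma bound

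The next lemma runs a multiscale construction like that of [9], keeping track of the mass.

**Lemma 3.** *If $n'\ge Cn$ and $\Sigma(n,n')\le\eta/2$, then $\kappa=\kappa(n)$ satisfies*
$$\kappa\ge c\Delta,\qquad \log(n'/n)\le C(\kappa/\Delta)^{4/3}+C\lambda .$$

*Proof.* Write $t=t(n)$ and $\tau=\tau(n)$. Use the envelopes of range $r=Cn$ from (6). All ground states below lie between them, so only the spins of $G_r$ are free. Deleting the bonds between free spins that touch a cut of cost $b$ changes each energy by at most $4b$ and decouples the two sides. We call this *cutting*.

*Fluctuations.* Let $\Phi_U$ be the ground energy in $U$ with boundary condition $\underline A_r$, minus that with $\overline A_r$. Suppose that $U$ has diameter at most $n'/2$, and that $Z\subset U$ is farther than $2r+1$ from $U^c$ and contains $c|Z|/n^2$ disjoint boxes of radius $n$. Let the variable $Y$ and the event $\mathcal G$ depend only on fields outside $Z$, with $P(\mathcal G)\ge1-\eta/8$. Then
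$$E\big[|\Phi_U-Y|;\mathcal G\big]\ge c\Delta t\sqrt{|Z|}.\tag{8}$$

To prove this, put $\zeta=g(Z)/\sqrt{|Z|}$ and fix the orthogonal Gaussian coordinates. The derivative $\partial_\zeta\Phi_U$ equals $\Delta|Z|^{-1/2}$ times the number of sites of $Z$ at which the two ground states differ. By (5), each box holds at least $tn^2$ such sites with probability at least $\eta/2$. Choose $K$ with $P(|\zeta|>K)\le\eta/8$. Every increasing Lipschitz function $\varphi$ and constant $y$ satisfy
$$E|\varphi(\zeta)-y|\ge c_KE[\varphi'(\zeta);|\zeta|\le K].$$
This gives (8).

Take first $Z=\Lambda_n$ and $U=\Lambda_{Cn}$. Let $\mathcal G$ be the existence of a circuit of cost $C\tau n$ that surrounds $Z$ at distance greater than $2r+1$. After cutting, the inside contributes equally to both energies, and the outside does not depend on the fields in $Z$. Thus $|\Phi_U-Y|\le C\tau n$ on $\mathcal G$ for a suitable $Y$. Now (8) gives $\kappa\ge c\Delta$.

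*Cells.* Put $\theta=\theta_0(\Delta/\kappa)^{2/3}$ with a small constant $\theta_0$, and let $w=M^2n$ and $\ell_j=5^jM^3n$. A cell of level $j$ has an axis of slope $a$, with $|a|\le2/\theta$, over an interval $[x_0,x_1]$ of length $\ell_j$. Its interior $U$ consists of the sites with $x_0<x<x_1$ whose vertical distance from the axis is at most
$$w+\theta\min(x-x_0,\,x_1-x).$$
Its *ends* are the sites on the columns $x_0,x_1$ within $w$ of the axis. The remaining neighbors of $U$ form its *top* and *bottom*.

Hold the ends at $\underline A_r$. Let $F^{\sigma\sigma'}$ be the ground energy with envelope $\sigma$ on the top and $\sigma'$ on the bottom, where $+$ means $\overline A_r$ and $-$ means $\underline A_r$. Energies are computed in one large box, with all other sites held at $\underline A_r$. By submodularity,
$$\mathcal T=F^{+-}+F^{-+}-F^{++}-F^{--}\ge0 .$$

Attaching a set $P\subset U$ to the top, or to the bottom, defines energies $F_1$, or $F_2$. They satisfy
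$$\begin{aligned}F^{+-}-F^{++}&\le F_1^{+-}-F_1^{++},&\quad F^{-+}-F^{--}&\le F_1^{-+}-F_1^{--},\\ F^{-+}-F^{++}&\le F_2^{-+}-F_2^{++},&\quad F^{+-}-F^{--}&\le F_2^{+-}-F_2^{--}.\end{aligned}\tag{9}$$
For the first inequality, take the minimizers of $F^{++}$ and $F_1^{+-}$. Their union is admissible for $F_1^{++}$ and their intersection for $F^{+-}$, so submodularity applies. The others are proved in the same way.

In particular, attaching sites can only increase $\mathcal T$. The total slack in (9) is at least the absolute difference of the slacks in its first and last inequalities. Hence
$$2\mathcal T\le\mathcal T_1+\mathcal T_2-|F^{--}-F^{++}-Y|,\tag{10}$$
where $Y$ is the difference of the first and last right-hand sides. It does not depend on fields farther than $2r+1$ from $P^c$.

*Refinement.* A cell of level $j+1$ contains an upper and a lower chain of five cells of level $j$, with slopes
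$$a,\quad a\pm\theta,\quad a,\quad a\mp\theta,\quad a .$$
Let $P$ be the sites over the middle fifth whose vertical distance from the axis is at most $\theta\ell_j/4$. This set lies between the chains. Let $Z$ be $P$ shrunk by one half about its center.

By (6), cuts at resolution $Mn$ exist with overwhelming probability. The exceptional event is negligible in expectation, since $\mathcal T\le C|U|$ and $\tau\ge c\Delta n^{-2}$. We use these cuts in three ways.

1. A cut along the axis of a level-0 cell separates its top from its bottom. Hence $\mathcal T\le C\tau(1+|a|)\ell_0$.
2. In $\mathcal T_1$, hold the four inner ends of the lower chain at $\underline A_r$. They are surrounded in $U\setminus P$ by circuits of cost $C\tau w$. By cutting, each of the four energies changes by a common amount, up to $C\tau w$. Now attach all sites outside the chain to the top or bottom. The five cells decouple, so $\mathcal T_1$ is at most the sum of their $\mathcal T$'s plus $C\tau w$. Treat $\mathcal T_2$ likewise with the upper chain.
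3. Cutting around the two ends shows that $F^{--}-F^{++}$ equals $\Phi_U$, up to $C\tau w$ and a term independent of the fields in $Z$. Thus (8) applies to the last term in (10).

Let $T_j(a)$ be the supremum of $E\mathcal T/\ell_j$ over cells of level $j$ and slope $a$. Since $w/\ell_0\le\theta^2$, we obtain $T_0(a)\le C\tau(1+a^2)$ and, while the diameters are at most $n'/2$,
$$T_{j+1}(a)\le\tfrac15\big[3T_j(a)+T_j(a+\theta)+T_j(a-\theta)\big]+C\tau\theta^2-c\Delta t\sqrt\theta .$$
As $\Delta t\sqrt\theta=\theta_0^{-3/2}\tau\theta^2$, iteration gives
$$T_j(0)\le C\tau(1+j\theta^2)-c\,\theta_0^{-3/2}\tau j\theta^2 .$$
For small $\theta_0$ this is negative at $j=\theta^{-2}$. The diameters must therefore exceed $n'/2$ by that level, which is the second assertion. ∎

Starting from any $n$, apply Lemma 2 repeatedly for as long as $p\le p_*$. Each stage halves $\kappa$. Lemma 3 bounds the length of each stage and allows only $C\lambda$ stages. Consequently there is a scale $k\ge n$ with
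$$p(k)\ge p_*,\qquad\log(k/n)\le C(\kappa(n)/\Delta)^{4/3}+C\lambda^2.\tag{11}$$

### C. Tortuosity

This part follows ideas of [17] and [3,4]. Say that $\mathsf S(s,w)$ holds if, with overwhelming probability, every path in $G_w$ whose ends are at distance $d\ge w$ has at least $sd$ steps. Trivially $\mathsf S(1,1)$ holds.

**Lemma 4.** *If $\mathsf S(s,w)$ holds, $k\ge\max(100w,M)$ and $p(k)\ge p_*$, then $\mathsf S((1+c)s,M^2k)$ holds.*

*Proof.* Let $u$ be a large constant, and consider a tube of length $uk$ and half-width $k/10$. With probability at least $p_*/2$, a box contains a hole of extent at least $k/\sqrt2$ across the tube's direction. By choosing among boundedly many offsets, we can place the box so that a hole crosses the tube with probability at least $cp_*$. Using $cu$ disjoint boxes, the tube is blocked for paths in $G_{4k}$ except with probability $e^{-cu}$.

Call a block of side $2uk$ good if all such tubes starting in or next to it, with endpoints on the grid $(k/100)\mathbb Z^2$, are blocked. This fails with probability at most $Cu^4e^{-cu}$.

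Mark a path each time it has moved a distance $uk$ from the previous mark. By (b), with overwhelming probability at least $cd/(uk)$ marks lie in good blocks. After such a mark the path deviates by at least $k/100$ from the next chord. Inserting the deviating point lengthens the polygon by $ck/u$. All sides are at least $w$ long, so $\mathsf S(s,w)$ applies to each. The total length of the polygon is at least $d-uk+cd/u^2$. ∎

If $\mathsf S(s,w)$ holds and $n\ge100w$, then $\kappa(n)\le C/s$. Indeed, the level sets of the distance from $\Lambda_{n/2}$ within $D_{\Lambda_{2n}}$ give $sn/4$ disjoint separating sets. Planar duality turns the smallest into a circuit of cost at most $4X_n/(sn)$.

Now alternate (11) and Lemma 4. After $C\lambda$ rounds we obtain $\mathsf S(\Delta^{-10},w)$, with $w\ge M$ and
$$\log w\le\sum_{i\le C\lambda}\big[C(1+c)^{-4i/3}\Delta^{-4/3}+C\lambda^2\big]\le C\Delta^{-4/3}.$$

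*End of the proof of Proposition 1.* Let $4w\le n\le w^2$. Let $\phi$ equal $\Delta^5/n$ on $\Lambda_{2n}\setminus\Lambda_{n/2}$ and vanish elsewhere. For $0\le j\le\Delta^{-2}$, let $E_j$ be the event $0\in D_{\Lambda_{3n}}(h+j\phi)$.

If $E_i$ and $E_j$ both occur, with $i<j$, then
$$V=A^+_{\Lambda_{3n}}(h+i\phi)\setminus A^-_{\Lambda_{3n}}(h+j\phi)\subset D_{\Lambda_{3n}}(h+i\phi)$$
contains a site of $\partial\Lambda_n$. By (a), the tortuosity bound also holds for $h+i\phi$. Intrinsic balls of $V$ around this site therefore stay in the shifted annulus up to radius $\Delta^{-10}n/4$. By Lemma 1 they grow by a factor $1+\Delta^5/8n$ at each step. They would reach $\exp(c\Delta^{-5})$ sites, which is impossible. So, with overwhelming probability, at most one $E_j$ occurs.

Each $E_j$ implies $0\in D_{\Lambda_{n/2}}$, an event unaffected by the shift. Applying (a) conditionally on the fields in $\Lambda_{n/2}$ gives $P(E_j)\ge m(3n)-C\Delta^2m(n/2)$. Summing over $j$,
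$$m(3n)\le C\Delta^2m(n/2)+e^{-cM}.$$
Iteration yields $m(w^2)\le Cw^{-20}+2e^{-cM}$. Hence $t(w^2)=0$, the desired contradiction. ∎

## IV. PERCOLATION WITH AN EXTERNAL FIELD

We first record some consequences of the hypothesis
$$\Pi(n)\ge c_0\ \text{ for all }n\le L,\qquad m(R)\le L^{-10}.\tag{12}$$
From now on constants may depend on $c_0$.

Let $\omega_x$ be the spin at $x$ in $A^-_{\Lambda_R(x)}$. It is an increasing function of the fields within distance $R$, and $\omega\subset A_\infty$. At $H=0$ the two configurations agree on $\Lambda_{10L}$ except with probability $CL^{-8}$.

By (d), both colors of $\omega$ then have rectangle crossings and annulus circuits with probability at least $c$, on all scales up to $L$. Well-separated annuli are independent. Hence, for some $\alpha\in(0,1]$ and all $R\le k\le L$,
$$P(\text{a one-colored $*$-path joins }\Lambda_{2R}\text{ to }\partial\Lambda_k)\le C(R/k)^\alpha.\tag{13}$$

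We now assume (3), which is proved in Section V, and deduce (2).

*Lower bound.* Put $n=L_p$. The state $A^+_{\Lambda_{3n}}$ has an up path from $\Lambda_n$ to $\partial\Lambda_{2n}$ with probability at most $\eta_0+Cn^2m(n)\le2\eta_0$, by Proposition 1. By (a), this probability is at most $3\eta_0$ for $0\le H\le c\Delta/n$. The event is local and $A_\infty\subset A^+_{\Lambda_{3n}}$. So (b) gives exponential decay of up domains on the scale $n$. This proves the tail bound of the Theorem and
$$H_c\ge c\Delta/L_p .\tag{14}$$

*Upper bound.* Hypothesis (12) holds with $c_0=\eta_0$, $L=L_p-1$ and $R=\xi^2\le L^{1/4}$. Let $f$ indicate a lengthwise up crossing of $[0,3L]\times[0,L]$ in $\omega$. Determine $f$ by exploring the down $*$-clusters that meet a uniformly chosen horizontal line.

A field is inspected only if it is within $\sqrt L$ of the line, or if a down $*$-path runs from its $2R$-neighborhood to distance $\sqrt L/2$. For $H\ge0$, monotonicity and (13) give $\delta_x\le CL^{-\alpha/4}$. By (4),
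$$\Delta\,\partial_HEf=\mu(\mathbb Z^2)\ge cL^{\alpha/4}\,Ef\,(1-Ef).$$
Since $Ef\ge c$ at $H=0$, it is arbitrarily close to 1 at $H=L^{-\alpha/8}$ when $\Delta$ is small. By (b), overlapping crossings then form an infinite cluster of $\omega\subset A_\infty$. Thus $H_c\le L^{-\alpha/8}$, and (2) follows.

## V. PERCOLATION AT $H=0$

Add a vertex at the center of each plaquette and join it to the four corners. The result is a triangulation $\mathbb T$. However the centers are colored, a square has either a horizontal up crossing or a vertical down crossing in $\mathbb T$, and not both.

### A. Spanning probability

The first lemma is a Gaussian version of the lower bound for upright matchings [18].

**Lemma 5.** *In a square of large side $N$, let $Y$ range over the sets of sites below decreasing curves joining two opposite corners. Then $E\max g(Y)\ge cN(\log N)^{3/4}$.*

*Proof.* Start with the diagonal, and take $\theta=(\log N)^{-1/2}$. For $c\log N$ generations, replace each segment by its upper or lower five-piece chain from Lemma 3. Stop refining a segment if its slope leaves $[-3/2,-1/2]$. All resulting curves are decreasing.

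Let $\Psi(I)$ be the largest change of $g(Y)$ obtainable by refining a segment $I$ of width $\ell$. The central set $Z$, of size $c\theta\ell^2$, lies between the two chains and is untouched by their refinements. Thus $\Psi(I)$ is a maximum of two terms whose difference is $g(Z)$ plus an independent variable. Therefore
$$E\Psi(I)\ge\tfrac12\sum_{\text{ten children }I'}E\Psi(I')+c\sqrt\theta\,\ell .$$
The slope of a uniformly chosen descendant is a symmetric random walk with steps at most $\theta$. By Kolmogorov's inequality it stays in the allowed range with probability at least $1/2$. Each generation therefore contributes $c\sqrt\theta N$. ∎

Orient the domain walls with up spins on their left. Say that an annulus has *four walls* if it is crossed by four edge-disjoint, noncrossing wall paths, alternately inward and outward.

**Lemma 6.** *Let $\epsilon$ be a sufficiently small constant, and suppose that $\epsilon\le\Delta(\log N)^{3/4}\le2\epsilon$. Put $U=\Lambda_N\setminus\Lambda_{\epsilon^2N}$. Outside an event of probability $e^{-c_\epsilon\Delta^{-2}}$, determined by the fields in $U$, no ground state in $U$ has four walls.*

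*Proof.* In this proof $c,C$ do not depend on $\epsilon$. Set the fields in the inner box to zero. Let $P_1,P_2$ be the horizontal and vertical boundary lengths of a set. We require three properties.

1. Every $Y\subset\Lambda_N$ satisfies
$$|h(Y)|\le C\epsilon\min\big(P_1+P_2,\ \epsilon^{1/2}P_1+\epsilon^{-1/2}P_2,\ \epsilon^{-1/2}P_1+\epsilon^{1/2}P_2\big).$$
2. Every rectangle in $\Lambda_N$ has field sum at most $\epsilon^{3/2}N$ in absolute value.
3. For each sign, some decreasing staircase across $[N/4,N/2]^2$ cuts off a set $Y$ with $\pm h(Y)\ge c\epsilon N$.

For the first property, split each site into a row or column of $k=\lceil1/\epsilon\rceil$ sites carrying independent Gaussians of variance $1/k$, and apply (c). Setting some fields to zero decreases the expected maxima, by Jensen's inequality. Gaussian concentration applies because $|Y|\le P_1P_2$. The second property follows from a union bound, and the third from Lemma 5 and concentration. The total failure probability is at most $e^{-c_\epsilon\Delta^{-2}}$.

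Suppose that a ground state $A$ has four walls, and let $\gamma,\gamma'$ be consecutive ones. Let $\beta$ be a dual path between their outer ends, homotopic in the annulus to the outer arc of their sector. Close up $\beta$, the reversed walls and the inner arc of the sector. The winding number $W$ of this closed walk is supported in $U$.

Decompose the integer-valued function $1_A+W$ into level sets. Level one is a competitor for $A$. Every other level contributes nonnegative energy, by property 1. Hence
$$|\gamma|+|\gamma'|\le|\beta|+C\epsilon^2N-\sum_xh_xW_x .\tag{15}$$
The same decomposition extends property 1 to winding numbers of closed walks.

First take $\beta$ to be the outer arc, and add the four inequalities. The four walls have total length at most $4N(1+C\epsilon)$, while each has length at least $N(1-\epsilon^2)$. Each therefore ends within $C\epsilon N$ of the midpoint of a side and makes at most $C\epsilon N$ steps transverse to the corresponding axis. By (15), each arc has length at least $2N(1-C\epsilon)$. So the four midpoints are distinct.

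Now take the walls ending near $(N,0)$ and $(0,N)$. Let $\beta$ run horizontally to $x=N/2$, vertically to $(N/2,N/4)$, along a staircase from property 3, and then horizontally and vertically to the other end. This path is monotone, so $|\beta|\le|\gamma|+|\gamma'|+C\epsilon^2N$. Thus (15) gives $\sum h_xW_x\le C\epsilon^2N$.

On the other hand, $W$ is a signed sum of $1_Y$, boundedly many rectangles, and three winding numbers. Two of these come from a wall closed up by a straight line. They have length $CN$ along one axis and $C\epsilon N$ along the other. The third comes from a walk of length $C\epsilon N$ near the center. Properties 1 and 2 give
$$\sum_xh_xW_x=\pm h(Y)+O(\epsilon^{3/2}N).$$
Choosing the appropriate staircase gives $c\epsilon\le C\epsilon^{3/2}$, a contradiction. ∎

Fix $\epsilon$ and put $\ell=\exp((2\epsilon/\Delta)^{4/3})$. There are $c\Delta^{-4/3}$ disjoint concentric annuli in $\Lambda_\ell$ to which Lemma 6 applies. All of them have four walls with probability at most $\exp(-c\Delta^{-10/3})$.

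Let $n\ge2\ell$. Suppose that no up path crosses $[-n,n]\times[-2n,2n]$ horizontally and no down path crosses $[-2n,2n]\times[-n,n]$ vertically. Then a down $*$-path crosses the first rectangle vertically, and an up $*$-path crosses the second horizontally.

Outside $\Lambda_n$, color the centers down in the first rectangle and up elsewhere. Inside $\Lambda_n$, switch the centers one at a time from up to down. The horizontal up crossing of $\Lambda_{2n}$ in $\mathbb T$ is lost at some step. That center has four alternating arms, so all the annuli around it have four walls. By symmetry, each of the two original crossings has probability at least
$$\tfrac12-Cn^2\exp(-c\Delta^{-10/3}).$$
Covering the starting side by three boxes gives $\Pi(n)\ge1/7$ for $2\ell\le n\le\exp(c'\Delta^{-10/3})$.

For $n\le2\ell$, (c) and concentration show that, with probability $1-o(1)$, every nonempty $Y\subset\Lambda_{4\ell}$ has $|h(Y)|<\operatorname{Per}(Y)$. No domain is then contained in this box, so $\Pi(n)\ge1/2-o(1)$. This proves the lower bound in (3).

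The rest of this section proves the following statement, valid at every disorder strength.

**Proposition 2.** *If (12) holds and $R$ exceeds a sufficiently large constant, then*
$$\log L\le C(1+\Delta^{-2})\log R .$$

### B. Forced circuits

A contact must be built also on scales below $R$, where spins are strongly dependent. The next lemma allows this at a cost that is uniform in the scale.

**Lemma 7.** *Assume (12). For $C\le k\le L$, the state $A^-_{\Lambda_{Ck}}$ has an up circuit around $\Lambda_k$ in $\Lambda_{2k}$ with probability at least $e^{-C(1+\Delta^{-2})}$.*

*Proof.* Let $n=k/100$ and $\delta=200/n$. Define
$$V_U=A^+_U(h)\setminus A^-_U(h+\delta),\qquad Y(z)=|V_{\Lambda_{2n}(z)}\cap\Lambda_n(z)| .$$
Write $V=V_{\Lambda_{9n}}$. Apply Lemma 1 to $V\cap\Lambda_j$ and sum over $6n\le j<7n$. By monotonicity in the domain,
$$100\,|V\cap\Lambda_n|\le\sum_zY(z),\tag{16}$$
where $z$ runs over the 56 points of $n\mathbb Z^2$ with $|z|_\infty=7n$. These variables are independent of $Y(0)$.

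Let $\eta'=\min(c_0/2,1/112)$, and let $Q$ be the least integer with $P(Y(0)>Q)\le\eta'$.

Suppose first that $Q\ge1$. With probability at least $\eta'/2$ we have $Y(0)\ge Q$ while all the $Y(z)$ are at most $Q$. Then (16) gives $|V\cap\Lambda_n|<Y(0)$. As in (5), the annulus $\Lambda_{2n}\setminus\Lambda_n$ must be crossed by an up path of $A^-_{\Lambda_{9n}}(h+\delta)$ or by a down path of $A^+_{\Lambda_{9n}}(h)$. By symmetry and monotonicity, the first event is at least as likely as the second.

Suppose next that $Q=0$. With probability at least $1-\eta'$ we have $A_\infty(h)\cap\Lambda_n\subset A^-_{\Lambda_{2n}}(h+\delta)$. By (12), the latter state crosses $\Lambda_n\setminus\Lambda_{n/2}$ with probability at least $c_0/2$.

In both cases the invariant, positively associated set $\underline A_{9n}(h+\delta)$ crosses an annulus of size comparable to $n$ with probability at least $c$. By (d), it contains the required circuit with probability at least $c$. On $\Lambda_{2k}$ it is contained in $A^-_{\Lambda_{Ck}}(h+\delta)$. The shift has bounded norm on that box, so (a) finishes the proof. ∎

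### C. Red boxes

Color the sites by $\omega$, and let each center be up independently with probability $q$. Let $f$ indicate a horizontal up crossing of $\Lambda_L$ in $\mathbb T$, and put $\mu(B)=E[f\,g(B)]$. All estimates below are uniform in $q$.

In analogy with the red sites of percolation, call a box *red* if the crossing occurs when the box is made entirely up and fails when it is made entirely down. Let $a(x,r)$ be the probability that $\Lambda_r(x)$ is red. Let $\nu(x)$ be the probability that the center $x+(\frac12,\frac12)$ is red. Russo's formula gives $\partial_qEf=\sum_x\nu(x)$.

Fix $r_0=R^{1+4/\alpha}$. We may assume $r_0\le L^{1/4}$, since otherwise Proposition 2 holds. Below, $r\ge10R$ and $\Lambda_{4r}(x)\subset\Lambda_L$.

*Redness implies influence.* Let $\mathcal F$ contain the centers and the fields outside $\Lambda_{4r}(x)$. Let $E^+$ be the event that the crossing occurs when $\Lambda_r(x)$ is made up, and $E^-$ the event that it fails when this box is made down. A circuit of the appropriate color around $\Lambda_r(x)$ realizes either modification. Harris's inequality gives
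$$P(f=1\mid\mathcal F)\ge cP(E^+\mid\mathcal F),\qquad P(f=0\mid\mathcal F)\ge cP(E^-\mid\mathcal F).\tag{17}$$
The box is red on $E^+\cap E^-$. By (4) with $\delta_x=1$,
$$a(x,r)\le C\,E\operatorname{Var}(f\mid\mathcal F)\le C\mu(\Lambda_{4r}(x)).\tag{18}$$

*Influence implies redness.* Condition on the centers and on the fields outside $\Lambda_{2r}(x)$. If these do not determine $f$, then $\Lambda_{3r}(x)$ is red. In that case, determine $f$ by exploring up clusters inward from the known region. By (13), each field in $\Lambda_r(x)$ is inspected with conditional probability at most $C(R/r)^\alpha$. The second bound in (4) gives
$$\mu(\Lambda_r(x))\le Cr(R/r)^{\alpha/2}\,a(x,3r).\tag{19}$$
This is the mechanism behind the four-arm bounds of [19].

*The total influence is large.* Four independent rectangle crossings of alternating colors give $a(0,L/8)\ge c$. For $L/2\le n\le3L/4$, condition on the centers and on the fields outside $\Lambda_n$. By (18), the mean conditional variance of $f$ is at least $c$.

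Explore the up clusters meeting a uniformly chosen vertical line. By (13), fields in $\Lambda_{n-\sqrt L}$ are inspected with conditional probability at most $CL^{-\alpha/4}$. Thus (4) gives
$$c\le L^{-\alpha/4}\mu(\Lambda_n)+\mu(\Lambda_n\setminus\Lambda_{n-\sqrt L}).$$
Averaging over $n$,
$$\mu(\Lambda_{3L/4})\ge cL^{\alpha/4}.\tag{20}$$

### D. From red boxes to red plaquettes

Take $r=r_0$ and $x\in\Lambda_{7L/8}$. We first separate the arms of a red box, in the spirit of [20], and then join them at one plaquette.

*Separation.* Number the sides of $\Lambda_L$ cyclically, starting from the left. In $\Lambda_L\setminus\Lambda_{5r}(x)$, let $\mathcal C_i$ be the cluster of side $i$, up for odd $i$ and down for even $i$.

Suppose that $\Lambda_r(x)$ is red, and give each side its color as a boundary condition. The interface starting at the corner between sides $i$ and $i+1$ must reach $\Lambda_{5r}(x)$. Otherwise it would decide the crossing outside this box. Along it runs a path $\gamma_i\subset\mathcal C_i$ whose vertices, away from $\partial\Lambda_L$, are all adjacent to $\mathcal C_{i+1}$.

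For $y\in R\mathbb Z^2$ with $10r\le|y-x|_\infty\le20r$, call $\Lambda_{10R}(y)$ a *contact* if it meets both $\mathcal C_1$ and $\mathcal C_3$, or both $\mathcal C_2$ and $\mathcal C_4$. Each alternative is $\mathcal F$-measurable. The first, together with $f=0$, makes $\Lambda_{10R}(y)$ red. So does the second together with $f=1$. By (17) and (18),
$$P\big(\Lambda_r(x)\text{ is red and }\Lambda_{10R}(y)\text{ is a contact}\big)\le Ca(y,10R)\le C\mu(\Lambda_{40R}(y)).$$

Each contact meets at most $CR$ of the squares $\partial\Lambda_{r'}(x)$ with $11r\le r'\le19r$. Let $b(x)$ be the probability that $\Lambda_r(x)$ is red and one of these squares meets no contact. Markov's inequality gives
$$a(x,r)\le b(x)+C\frac Rr\,\mu(\Lambda_{30r}(x)).\tag{21}$$

On the event defining $b(x)$, stop $\gamma_i$ at its first visit $z_i$ to such a square. Then $z_i$ is farther than $5R$ from $\gamma_{i-1}$ and $\gamma_{i+1}$. Indeed, closeness to $\gamma_{i+1}$ would give a contact between $\mathcal C_i$ and $\mathcal C_{i+2}$. Closeness to $\gamma_{i-1}$ would give one between $\mathcal C_{i-1}$ and $\mathcal C_{i+1}$.

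*Joining the arms.* Fix one of the at most $Cr^5$ possible choices of $r',z_1,\dots,z_4$. Let $\mathcal S$ be the event that there are four paths of alternating colors, from the four sides to the $z_i$, that otherwise stay outside $\Lambda_{r'}(x)$ and have the separation just described.

We draw four curves from the $z_i$ to $x$. Use the depth $d=r'-|y-x|_\infty$, and normalized arc length on concentric squares as an angle. Keep the angles fixed for $d\le2R$. Between $d=2R$ and $d=r'/2$, interpolate them linearly to the four diagonal directions, preserving their cyclic order. Then follow the diagonals.

The angular gaps are convex combinations of the initial gaps and $1/4$. The curves therefore have bounded speed in $d$ and mutual distances at least $c\min(d,r'-d)$. Surround them by disjoint tubes $W_i$ of width $c'\min(d,r'-d)$. Complete the tubes by paths of bounded length to the $z_i$ and to the four corners of the plaquette at $x$. Each $W_i$ is farther than $R$ from the two arms of the opposite color.

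Let $\mathcal W_i$ be the event that a path of the color of arm $i$ joins $z_i$ to its corner, in the ground state of $W_i$ with the opposite boundary condition. Such a path is provided by a chain of $C\log r$ overlapping circuits, of sizes proportional to the local width, together with boundedly many sites at the ends where the field has the right sign and exceeds 4 in absolute value. Lemma 7 and Harris's inequality give
$$P(\mathcal W_i)\ge\exp[-C(1+\Delta^{-2})\log r].$$

Condition on the centers and on the fields outside the tubes. Since $\omega$ has range $R$, the event $\mathcal S$ is increasing in the fields of $W_1\cup W_3$ and decreasing in those of $W_2\cup W_4$. The same is true of each $\mathcal W_i$. Harris's inequality, with the latter fields reversed, yields
$$P\Big(\mathcal S\cap\bigcap_i\mathcal W_i\Big)\ge P(\mathcal S)\prod_iP(\mathcal W_i).$$
The four new paths are present in $A_\infty$, and hence in $\omega$ except with probability $CL^{-8}$. They make the center of the plaquette red. Summing over the choices,
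$$b(x)\le e^{C(1+\Delta^{-2})\log R}\big(\nu(x)+L^{-8}\big).\tag{22}$$

*Proof of Proposition 2.* Combine (19) at radius $r/3$ with (21). Since $R(R/r)^{\alpha/2}=1/R$,
$$\mu(\Lambda_{r/3}(x))\le Cr\,b(x)+\frac CR\,\mu(\Lambda_{30r}(x)).\tag{23}$$
We have $\mu(\Lambda_L)\le CL$ by (4). Together with (20) and $r\le L^{1/4}$, this gives an $n\in[3L/4+r,\,7L/8]$ such that $\mu(\Lambda_{n+30r})\le2\mu(\Lambda_{n-r})$.

Sum (23) over $x\in\Lambda_n$. The left side is at least $cr^2\mu(\Lambda_{n-r})$, and for large $R$ it absorbs the last term. Using (20) and (22),
$$cL^{\alpha/4}\le e^{C(1+\Delta^{-2})\log R}\big(\partial_qEf+1\big).$$
Integrating over $0\le q\le1$ proves the proposition. ∎

*End of the proof of the Theorem.* For small $\Delta$, take $R=\xi^2$ and $L=\exp(C'\Delta^{-10/3})$. Proposition 1 gives $m(R)\le L^{-10}$ and $\log R\le C\Delta^{-4/3}$. For large $C'$, the conclusion of Proposition 2 fails. Hence $\Pi(n)<\eta_0$ for some $n\le L$. This is the upper bound in (3), and Section IV now gives (2).

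Finally, fix any $\Delta>0$. By [3,4], $m(n)$ decays exponentially, so $m(R)\le L^{-10}$ for $R=\log^2L$ and large $L$. Proposition 2 then excludes $\inf_n\Pi(n)>0$. Each $\Pi(n)$ is positive, so $\Pi(n)<\eta_0$ for arbitrarily large $n$. The proof of (14) applies at such a scale and gives $H_c>0$. ∎

## VI. CONCLUSIONS

The percolation lines of up and down spins do not meet at any positive disorder. They approach each other as $\exp[-\Theta(\Delta^{-10/3})]$, faster than the exponential alternative considered in [5]. The zero-field ground state has two very different lengths: magnetic order is lost at $\log L\asymp\Delta^{-4/3}$, while spanning persists until $\log L\asymp\Delta^{-10/3}$. This separation is consistent with the apparently critical zero-field domains found in [5–7].

The constants in the Theorem have not been evaluated, so the estimates give no numerical prediction in the range of those simulations. We have not shown that $\Delta^{10/3}\log(1/H_c)$ converges. Nor have we proved that the transition at $H_c$ has the exponents of independent percolation, as the data of [5] indicate.
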